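\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,enumitem,float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\level}{\mathrm{level}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\brho}{\bm{\rho}}
\newcommand{\bS}{\bm{S}}
\newcommand{\bH}{\bm{H}}
\newcommand{\Spec}{\textnormal{\textsc{Speculate}}}
\newcommand{\rms}[1]{\lVert #1\rVert_{L^2}}

\title{Speculative execution of decision trees:\\
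quantum speedups in depth need structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Here is a way to run a sequential query algorithm $T$ in few rounds. Fill in the
unknown part of the input at random many times, run $T$ on each completion, and
query at once every variable that any of these runs reads; then repeat. We show
that on random inputs this procedure keeps pace, up to a quadratic factor in the
number of rounds, with every parallel quantum algorithm.

Combined with the recent proof of the Aaronson--Ambainis conjecture, this gives a
parallel form of the classical simulation theorem. If a quantum algorithm makes
$t$ queries in $d$ rounds, then its acceptance probability can be approximated to
within $\eps$, on all but a $\delta$ fraction of inputs, by a deterministic
classical algorithm with either of the following costs:
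\begin{itemize}[leftmargin=0.5cm]
\item[$\circ$] $\poly(t,1/\eps,1/\delta)$ queries in $O(d^2)$ rounds;
\item[$\circ$] $9^d\cdot\poly(t,1/\eps,1/\delta)$ queries in $d$ rounds.
\end{itemize}
Earlier simulations that apply to every $d$ either may use $\poly(t)$ rounds or
have $d$ in the exponent of $t$. We leave open whether $O(d)$ rounds and
polynomially many queries always suffice.

The same analysis gives a general lifting theorem for sequentiality in the random
oracle model. If a classically generated puzzle resists classical solvers with
polynomially many queries in $R$ rounds, then it resists quantum solvers with
polynomially many queries in $\Omega(\sqrt R)$ rounds.
\end{abstract}

\section{Introduction}

Suppose that a quantum algorithm makes $t$ queries to an input $x\in\zo^n$ and
accepts with probability $p(x)$, and that we would like to estimate $p(x)$
classically for most $x$. Aaronson and Ambainis~\cite{AA14} proposed a greedy
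strategy:
\begin{enumerate}
\item Query a variable that has large influence on $p$;
\item Restrict $p$ according to the answer, and continue until $p$ is nearly
constant.
\end{enumerate}
They showed that $\poly(t)$ queries suffice if bounded low-degree polynomials
always have an influential variable. Turturean~\cite{Tur26} has now proved that
they do. For decision problems, then, a superpolynomial quantum saving in
\emph{queries} requires structured inputs.

Queries are not the only resource that a quantum algorithm might save. Many
quantum algorithms make their queries in a few parallel \emph{rounds}, and the
number of rounds is the query model's counterpart of circuit depth. The greedy
strategy chooses each query after seeing the previous answer. It leaves open the
possibility of a problem on unstructured inputs that a quantum algorithm solves
with $t$ queries in $\mathrm{polylog}(t)$ rounds, but that takes $t^{\Omega(1)}$
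rounds for every classical algorithm with $\poly(t)$ queries. That would be an
exponential speedup in depth. We show that no such problem exists.

\subsection{Speculative execution}

We will take a sequential algorithm as given and parallelize it. It is convenient
to work with the following class of input distributions. Let $\Sigma$ be a finite
alphabet and $\mu$ a product distribution on $\Sigma^n$. A \emph{restriction}
$\rho$ assigns values to a set $\dom(\rho)\subseteq[n]$ of variables, and
$\rho\circ y$ denotes the string $y$ with these values written over it.

\begin{definition}[Planted source]\label{def:planted}
A \emph{planted source of size $D$} is a random restriction $\brho$ with
$|\dom(\brho)|\le D$, together with the input $\bx=\brho\circ\by$, where
$\by\sim\mu$ is independent of $\brho$.
\end{definition}

The main example comes from a decision tree $T$ of depth $D$. If $\brho$ is the
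path that $T$ follows on a sample from $\mu$, then $\bx$ is itself a sample from
$\mu$, and $\brho$ is its path in $T$ (Lemma~\ref{lem:tree}).

\begin{figure}[H]
\centering
\fbox{\begin{minipage}{0.92\linewidth}
\vspace{3pt}
$\Spec(M,R)$, with query access to $\bx$:\vspace{4pt}

\quad Set $S_0=\emptyset$. For $j=1,\dots,R$:
\begin{enumerate}
\item (Guess) Draw $M$ independent samples from the distribution of $\brho$
conditioned on the observed value of $\bx_{S_{j-1}}$.
\item (Query) Let $S_j$ be the union of $S_{j-1}$ and the domains of these
samples. Query all of $S_j\setminus S_{j-1}$ in one round.
\end{enumerate}
\quad Return the string $\bz$ that agrees with $\bx$ on $S_R$ and is drawn afresh
from $\mu$ elsewhere.
\vspace{3pt}
\end{minipage}}
\caption{A classical algorithm with $R$ rounds of at most $MD$ queries each.}
\label{fig:spec}
\end{figure}

For a decision tree, a guess is just a run of $T$ on a random completion of the
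answers received so far, and it costs no queries. Procedures of this kind are
familiar from black-box separations in cryptography~\cite{IR89,BM09,MMV11}. Our
contribution is an analysis that compares the number of rounds with that of an
arbitrary quantum algorithm.

\subsection{This work}

We study the parallel form of the simulation problem:
\begin{center}
\emph{Can every $t$-query, $d$-round quantum algorithm be simulated on most
inputs\\ by a classical algorithm with $\poly(t)$ queries in $\poly(d)$ rounds?}
\end{center}
Escudero Guti\'errez, Saucedo, and Palazuelos~\cite{ESP26} treated the case
$d=1$. Blanc, Docter, Strassle, and Tan~\cite{BDST26a} gave a simulation for
$d$-round algorithms whose query bound is polynomial when $d$ is a constant. To
our knowledge the question was open for growing $d$. We discuss these and other
works in Section~\ref{sec:related}.

\section{Our results}

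Our main theorem answers the question positively.

\begin{theorem}[Polynomially many queries in $O(d^2)$ rounds]\label{thm:main}
Let $\calA$ be a quantum algorithm that makes $t$ queries to $x\in\zo^n$ in $d$
rounds and accepts with probability $p(x)$. For all $\eps,\delta\in(0,1)$ there
is a deterministic classical algorithm that makes $\poly(t,1/\eps,1/\delta)$
queries in
\[
O\!\left(d+\frac{d^2}{\log(2t/(\eps\delta))}\right)\le O(d^2)
\]
rounds, and approximates $p(x)$ to within $\eps$ for at least a $1-\delta$
fraction of inputs $x$.
\end{theorem}

In particular, polylogarithmically many quantum rounds can be replaced by
polylogarithmically many classical rounds. We can also preserve the number of
rounds exactly, with an overhead that depends only on $d$.

\begin{theorem}[No loss in rounds]\label{thm:exact}
In the setting of Theorem~\ref{thm:main}, the same approximation can be achieved
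with $9^d\cdot\poly(t,1/\eps,1/\delta)$ queries in $d$ rounds.
\end{theorem}

This bound is polynomial whenever $d=O(\log t)$. One cannot hope for fewer than
$d$ rounds, even if $\calA$ is classical, because of the standard example of
iterating a random function $d$ times.

\subsection{The guarantee for $\Spec$}

Both theorems follow from a statement about arbitrary planted sources, whose
proof does not use the Aaronson--Ambainis conjecture. An algorithm has
\emph{width} $t$ if it makes at most $t$ queries in each round. We write
$\calA(x)$ for the random classical output of $\calA$ on input $x$; it may be
of any length.

\begin{theorem}[$\Spec$ keeps pace with quantum algorithms]\label{thm:planted}
Let $t,d\ge1$ be integers and $\eps\in(0,1)$. Choose $M$ and $R$ in one of the
following ways:
\begin{enumerate}
\item[(a)] $M=\lceil 64\,t\,d^4K^2/\eps^2\rceil$ and
$R=\lceil 8d+128\,d^2/\ln K\rceil$, for any real $K\ge 2d/\eps$;
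\item[(b)] $M=\lceil 4\cdot 9^d\,t/\eps^2\rceil$ and $R=d$.
\end{enumerate}
Let $(\brho,\bx)$ be a planted source, and let $\bz$ be the output of
$\Spec(M,R)$. Then for every $d$-round quantum algorithm $\calA$ of width $t$,
the pairs
\[
(\brho,\calA(\bx))\qquad\text{and}\qquad(\brho,\calA(\bz))
\]
are within total variation distance $\eps$.
\end{theorem}

The classical algorithm knows $\bz$, so it can sample $\calA(\bz)$ without
further queries. Thus whatever $\calA$ learns about the planted restriction in
$d$ rounds, $\Spec$ learns in $O(d^2)$ rounds. Its queries depend on $\calA$
only through the numbers $t$ and $d$.

\subsection{Application: Sequentiality in the random oracle model}

A \emph{puzzle generator} is a classical randomized algorithm that makes at most
$D$ queries to an oracle $\bx\sim\mu$ and outputs a puzzle and a solution. A
\emph{solver} receives the puzzle, queries the same oracle, and succeeds if it
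outputs the solution. This covers time-lock puzzles. It also covers functions,
such as hash chains, that are meant to be slow to evaluate in parallel.

\begin{theorem}[Classical sequentiality implies quantum sequentiality]
\label{thm:puzzle}
Let $M$ and $R$ be as in either part of Theorem~\ref{thm:planted}.
\begin{enumerate}
\item[(i)] Suppose that the puzzles of a $D$-query generator are solved with
probability $q$ by a $d$-round quantum solver of width $t$. Then they are solved
with probability at least $q-\eps$ by an $R$-round classical solver of width
$MD$.
\item[(ii)] Let $g$ be computed by a decision tree of depth $D$, and suppose that
a $d$-round quantum algorithm of width $t$ outputs $g(\bx)$ with probability
$q\ge\eps$ for $\bx\sim\mu$. If $\bz$ is the output of $\Spec(M,R)$ for this
tree, then $\Pr[g(\bz)=g(\bx)]\ge(q-\eps)^2$.
\end{enumerate}
\end{theorem}

Part (i) bounds queries and rounds but not running time. The attack in part (ii)
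consists of $MR+1$ evaluations of $g$ on lazily sampled inputs, so for polynomial
$M$ and $R$ it is efficient whenever the tree can be run efficiently.

\section{Discussion and related work}

\subsection{Why the number of rounds is delicate}

For a hash chain there is a familiar way to show that a quantum algorithm cannot
get ahead of a classical one. In round $r$, replace the part of the chain beyond
position $r$ by independent values. The modified run knows nothing about the
hidden part, so it rarely queries it, and the errors of the $d$ rounds add up.

This does not work for a general planted source. $\Spec$ reads many variables
that are not planted, and it need not be able to tell which ones are. A run that
sees an independent value of a variable in one round and the true value in a
later round can tell, and this information may locate the rest of $\brho$. One
can avoid the leak by comparing with a new reference input in each round, but
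then the errors multiply. That argument gives the factor $9^d$ in
Theorem~\ref{thm:exact}.

To remove this factor, we assign to each set of simultaneous quantum queries a
single \emph{level}: the round in which $\Spec$ finishes reading the planted
variables in the set. We show that the amplitude on any one level controls the
amplitude on \emph{all} higher levels together (Lemma~\ref{lem:key}). Since
distinct levels are orthogonal, the tail must then decay geometrically, at a rate
that depends on $d$ and not on the width. We do not know whether the resulting
quadratic loss is necessary; see Remark~\ref{rem:limit}.

\subsection{Related work}\label{sec:related}

\paragraph{Simulation on most inputs.}
Turturean's theorem~\cite{Tur26} (see~\cite{BDST26b} for an exposition) and the
reduction in~\cite{AA14} give a sequential simulation, which we use as a black
box. Cakan, Khurana, and Tomer~\cite{CKT26} proved a strong form in which the
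simulator is guided by query weights. The bound on rounds that comes with these
simulations is their bound on queries, $\poly(t)$. The simulation
of~\cite{BDST26a} predates these results and has the number of rounds in the
exponent of $t$. The simulation of~\cite{ESP26} is nonadaptive and applies to
nonadaptive quantum algorithms. No analogue of Theorem~\ref{thm:main} holds for
general search problems, by the separation of Yamakawa and Zhandry~\cite{YZ24}.

\paragraph{Parallel query complexity.}
Jeffery, Magniez, and de Wolf~\cite{JMW17} conjectured that quantum and classical
round complexities of total functions are polynomially related at any given
width. Carolan, Gilani, and Vempati~\cite{CGV25} disproved this. Our setting
differs from theirs in two ways: the input is random, and the classical algorithm
may be polynomially wider.

\paragraph{Random oracles in cryptography.}
The idea of learning the likely queries of another party is due to Impagliazzo
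and Rudich~\cite{IR89} and was refined by Barak and Mahmoody~\cite{BM09}.
Mahmoody, Moran, and Vadhan~\cite{MMV11} used parallel versions of it to attack
time-lock puzzles. Attacks on protocols with one classical and one quantum party
appear in~\cite{ACC22,ACH23}. In these works the number of rounds is bounded in
terms of the honest parties' queries, whereas we bound it in terms of the rounds
of the best quantum solver.

Quantum sequentiality has been proved for particular constructions, including
hash chains and proofs of sequential work~\cite{Unr15,CFHL21,BLZ21}. Those
results have no quadratic loss, and some allow a verifier that queries the oracle
after seeing the answer, which Theorem~\ref{thm:puzzle} does not. The general
lifting theorem of Yamakawa and Zhandry~\cite{YZ21} loses a factor exponential in
the number of the challenger's queries. The width in Theorem~\ref{thm:puzzle} is
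linear in that number.

Finally, Lemma~\ref{lem:key} is a variant of the hybrid argument of Bennett,
Bernstein, Brassard, and Vazirani~\cite{BBBV97}. See~\cite{AHU19} for related
bounds for parallel queries.

\section{Preliminaries}

Random inputs, restrictions, sets, and histories are written in bold. For a
random vector or scalar $v$ we write $\rms{v}=(\E\|v\|^2)^{1/2}$, where
$\|\cdot\|$ is the Euclidean norm. This quantity obeys the triangle inequality.

A \emph{$d$-round quantum algorithm of width $t$} acts on a finite-dimensional
Hilbert space with an orthogonal decomposition
\[
\calH=\bigoplus_{I\subseteq[n],\ |I|\le t}\calH_I .
\]
One round of queries to $x\in\Sigma^n$ is a unitary $O_x$ that preserves each
$\calH_I$, and whose action on $\calH_I$ depends only on $x_I$. The usual parallel
oracle,
\[
|i_1,\dots,i_t\rangle|b_1,\dots,b_t\rangle|w\rangle\ \mapsto\
|i_1,\dots,i_t\rangle|b_1+x_{i_1},\dots,b_t+x_{i_t}\rangle|w\rangle,
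\]
has this form with $I=\{i_1,\dots,i_t\}$, and so does the version in which some
query slots are left unused. The algorithm starts in a fixed unit vector
$\psi_1$ and evolves by
\[
\psi_{r+1}(x)=U_r\,O_x\,\psi_r(x),\qquad r=1,\dots,d,
\]
where the $U_r$ are fixed unitaries. So $\psi_r(x)$ is the state just before
round $r$. The output $\calA(x)$ comes from a fixed measurement of
$\psi_{d+1}(x)$. Intermediate measurements can be deferred as usual. An algorithm
that makes $t$ queries in total has width $t$, and we may assume $1\le d\le t$.

\begin{fact}\label{fact:tv}
If the same measurement is applied to unit vectors $\psi$ and $\phi$, then the
two outcome distributions are within total variation distance $\|\psi-\phi\|$.
\end{fact}

Indeed, the trace distance is $\sqrt{1-|\langle\psi,\phi\rangle|^2}$, which is at
most $\|\psi-\phi\|$. The only other outside result that we need is the
sequential simulation theorem.

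\begin{theorem}[\cite{Tur26} together with {\cite[Theorem 3.3]{AA14}}]
\label{thm:AA}
Let $p:\zo^n\to[0,1]$ be the acceptance probability of a $t$-query quantum
algorithm. For all $\eps,\delta\in(0,1)$ there is a decision tree
$T:\zo^n\to[0,1]$ of depth $\poly(t,1/\eps,1/\delta)$ such that
$|T(x)-p(x)|\le\eps$ for at least a $1-\delta$ fraction of inputs $x$.
\end{theorem}

\section{Analysis of $\Spec$: Proof of Theorem~\ref{thm:planted}}
\label{sec:analysis}

Fix a planted source $\bx=\brho\circ\by$, a $d$-round quantum algorithm $\calA$
of width $t$, and integers $M,R\ge1$. Put
\[
\eta=\sqrt{t/M}.
\]
The proof has three steps.
\begin{itemize}[leftmargin=2.4cm]
\item[Section~\ref{sec:levels}] We define reference inputs that contain exactly
what $\Spec$ has learned about $\brho$, and we define levels. On the reference
input for round $j-1$, the quantum algorithm has little amplitude above
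level~$j$.
\item[Section~\ref{sec:key}] On the true input, we bound the amplitude above
level $j$ by the amplitude on level $j$ in earlier quantum rounds.
\item[Section~\ref{sec:potential}] We deduce that a potential function drops by a
fixed factor in each classical round.
\end{itemize}

\subsection{Reference inputs and levels}\label{sec:levels}

Let $\bH_j$ be the \emph{history} of $\Spec$ after $j$ rounds, consisting of all
of its guesses and all of the answers it has received. The history determines
$\bS_j$. For $0\le j\le R$, define the \emph{reference input} $\bz^{(j)}$ by
\[
\bz^{(j)}_i=\begin{cases}\bx_i&\text{if }i\in\bS_j,\\ \by_i&\text{otherwise.}
\end{cases}
\]
Note that $\bz^{(j)}$ and $\bx$ can differ only on $\dom(\brho)\setminus\bS_j$.

\begin{lemma}[What the history reveals]\label{lem:history}
Let $0\le j\le R$. Fix a value $h$ of $\bH_j$ that has positive probability, with
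queried set $S$ and answers $a\in\Sigma^S$. Conditioned on $\bH_j=h$:
\begin{enumerate}
\item The pair $(\brho,\by)$ has the same distribution as it has conditioned on
$\bx_S=a$.
\item The string $\bz^{(j)}$ is independent of $\brho$, and outside $S$ it is
distributed according to $\mu$.
\end{enumerate}
Consequently, $(\brho,\bH_R,\bz^{(R)})$ and $(\brho,\bH_R,\bz)$ have the same
distribution.
\end{lemma}

\begin{proof}
The distribution of each guess is determined by the history before it. Hence
\[
\Pr[\bH_j=h\mid\brho,\by]=c(h)\cdot\mathbf 1[\bx_S=a],
\]
where $c(h)$ is the product of the probabilities of the guesses recorded in $h$.
This proves the first claim. The event $\bx_S=a$ is determined by
$(\brho,\by_S)$. Since $\mu$ is a product distribution, that pair is independent
of $\by_{[n]\setminus S}$, which proves the second claim. Finally, conditioned on
$\bH_R$, the output $\bz$ also equals $a$ on $S$, is distributed according to
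$\mu$ outside $S$, and is independent of $\brho$.
\end{proof}

\begin{definition}[Level of a query set]
For $I\subseteq[n]$, let $\level(I)$ be the least $j\in\{0,\dots,R\}$ such that
\[
I\cap\dom(\brho)\subseteq\bS_j,
\]
or $R+1$ if there is no such $j$. Let $\Pi_j$ be the orthogonal projector onto
the sum of the spaces $\calH_I$ with $\level(I)=j$, and let
$\Pi_{>j}=\sum_{k>j}\Pi_k$.
\end{definition}

These projectors are random, and they are used only in the analysis. They commute
with every oracle $O_x$. If $\level(I)\le j$, then $\bx$ and $\bz^{(j)}$ agree on
$I$. Therefore
\begin{equation}\label{eq:agree}
O_{\bx}\,\Pi_k=O_{\bz^{(j)}}\,\Pi_k\qquad\text{for }0\le k\le j\le R.
\end{equation}

\begin{lemma}[A reference run rarely skips a level]\label{lem:fresh}
For $1\le j\le R$ and $1\le r\le d$,
\[
\rms{\Pi_{>j}\,\psi_r(\bz^{(j-1)})}\le\eta .
\]
\end{lemma}

\begin{proof}
Condition on $\bH_{j-1}$ and $\bz^{(j-1)}$. This fixes the unit vector
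$\phi=\psi_r(\bz^{(j-1)})$; write $\phi_I$ for its component in $\calH_I$. By
Lemma~\ref{lem:history}, the restriction $\brho$ and the $M$ guesses of round $j$
are now independent and identically distributed. Let $p_i$ be the conditional
probability that $i\in\dom(\brho)$. Then
\[
\Pr[\,i\in\dom(\brho)\setminus\bS_j\,]\le p_i(1-p_i)^M\le\frac1M .
\]
By a union bound, $\Pr[\level(I)>j]\le t/M$ whenever $|I|\le t$. So the
conditional expectation of $\|\Pi_{>j}\phi\|^2$ is
\[
\sum_I\|\phi_I\|^2\cdot\Pr[\level(I)>j]\le\frac tM=\eta^2 .\qedhere
\]
\end{proof}

\subsection{One level controls all higher levels}\label{sec:key}

We now turn to the run on the true input. For $0\le j\le R$ and $1\le r\le d$,
define
\[
\alpha_j(r)=\rms{\Pi_j\,\psi_r(\bx)},\qquad
\beta_j(r)=\rms{\Pi_{>j}\,\psi_r(\bx)} .
\]
Distinct levels are orthogonal, so
\begin{equation}\label{eq:pyth}
\beta_0(r)\le1\qquad\text{and}\qquad
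\beta_{j-1}(r)^2=\alpha_j(r)^2+\beta_j(r)^2\quad\text{for }1\le j\le R.
\end{equation}
The ordinary hybrid argument~\cite{BBBV97} shows that it is enough to make
$\beta_R$ small.

\begin{lemma}[The last tail bounds the error]\label{lem:error}
We have
$\ \rms{\psi_{d+1}(\bx)-\psi_{d+1}(\bz^{(R)})}\le2\sum_{r=1}^d\beta_R(r)$.
\end{lemma}

\begin{proof}
Let $e_r=\psi_r(\bx)-\psi_r(\bz^{(R)})$, so that $e_1=0$ and
\[
U_r^{-1}e_{r+1}=O_{\bz^{(R)}}\,e_r+(O_{\bx}-O_{\bz^{(R)}})\,\psi_r(\bx).
\]
By \eqref{eq:agree}, the last term has norm at most $2\|\Pi_{>R}\psi_r(\bx)\|$.
Hence $\rms{e_{r+1}}\le\rms{e_r}+2\beta_R(r)$, and we sum over $r$.
\end{proof}

In a hybrid argument, the discrepancy between two oracles can be charged to
either of the two runs. In the next lemma we divide it. Level $j$ is charged to
the true run, and all higher levels are charged to the reference run, where
Lemma~\ref{lem:fresh} applies.

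\begin{lemma}[Split hybrid argument]\label{lem:key}
For $1\le j\le R$ and $1\le r\le d$,
\[
\beta_j(r)\le\eta+2\sum_{s=1}^{r-1}\big(\alpha_j(s)+\eta\big).
\]
\end{lemma}

\begin{proof}
Write $O=O_{\bx}$ and $O'=O_{\bz^{(j-1)}}$. Write $u_s=\psi_s(\bx)$ and
$v_s=\psi_s(\bz^{(j-1)})$. Consider the operator
\[
W=O'\,\Pi_j+O\,(\mathrm{Id}-\Pi_j).
\]
On each $\calH_I$ it acts either as $O$ or as $O'$, so it is unitary. By
\eqref{eq:agree}, the oracles $O$ and $O'$ agree on all levels below $j$. Hence
\[
O-W=(O-O')\,\Pi_j\qquad\text{and}\qquad W-O'=(O-O')\,\Pi_{>j}.
\]
Now expand
\[
U_s^{-1}(u_{s+1}-v_{s+1})=Ou_s-O'v_s=W(u_s-v_s)+(O-W)\,u_s+(W-O')\,v_s .
\]
Since $O-O'$ has operator norm at most $2$, for every outcome of the randomness
we have
\[
\|u_{s+1}-v_{s+1}\|\le\|u_s-v_s\|+2\,\|\Pi_j u_s\|+2\,\|\Pi_{>j}v_s\| .
\]
Take $L^2$ norms, apply Lemma~\ref{lem:fresh} to the last term, and use
$u_1=v_1$. This gives
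\[
\rms{u_r-v_r}\le2\sum_{s=1}^{r-1}\big(\alpha_j(s)+\eta\big).
\]
Finally, $\beta_j(r)\le\rms{\Pi_{>j}v_r}+\rms{u_r-v_r}$, and the first term is at
most $\eta$ by Lemma~\ref{lem:fresh} again.
\end{proof}

\subsection{The potential function}\label{sec:potential}

From here on we use only \eqref{eq:pyth} and Lemmas~\ref{lem:error}
and~\ref{lem:key}. Fix $\gamma>0$. For a sequence $v(1),\dots,v(d)$, define the
discounted norm
\[
\|v\|_\gamma=\Big(\sum_{r=1}^d(1+\gamma)^{-2r}\,v(r)^2\Big)^{1/2}.
\]
Our potential after $j$ classical rounds is $\|\beta_j\|_\gamma^2$. By
\eqref{eq:pyth}, it is at most $d$ initially, and in round $j$ it decreases by
$\|\alpha_j\|_\gamma^2$.

\begin{lemma}[The potential decays geometrically]\label{lem:decay}
For every $\gamma>0$,
\[
\|\beta_R\|_\gamma\le
\max\Big\{4d^{3/2}\eta,\ \sqrt d\,\big(1+\gamma^2/16\big)^{-R/2}\Big\}.
\]
\end{lemma}

\begin{proof}
Fix $1\le j\le R$, and set $\alpha_j(s)=0$ for $s\le0$. For $k\ge1$, the shifted
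sequence $r\mapsto\alpha_j(r-k)$ has discounted norm at most
$(1+\gamma)^{-k}\|\alpha_j\|_\gamma$. Summing over $k$, the sequence
$r\mapsto\sum_{s<r}\alpha_j(s)$ has discounted norm at most
$\|\alpha_j\|_\gamma/\gamma$. The remaining terms in Lemma~\ref{lem:key} add up
to $(2r-1)\eta\le2d\eta$. Therefore
\begin{equation}\label{eq:step}
\|\beta_j\|_\gamma\le2d^{3/2}\eta+\frac2\gamma\,\|\alpha_j\|_\gamma .
\end{equation}
Suppose that $\|\beta_R\|_\gamma>4d^{3/2}\eta$. The potential is nonincreasing,
so $\|\beta_j\|_\gamma>4d^{3/2}\eta$ for every $j\le R$. Then \eqref{eq:step}
gives $\|\alpha_j\|_\gamma\ge\frac\gamma4\|\beta_j\|_\gamma$, and so
\[
\|\beta_{j-1}\|_\gamma^2=\|\beta_j\|_\gamma^2+\|\alpha_j\|_\gamma^2
\ge\big(1+\gamma^2/16\big)\,\|\beta_j\|_\gamma^2 .
\]
Applying this for $j=1,\dots,R$ and using $\|\beta_0\|_\gamma^2\le d$ completes
the proof.
\end{proof}

\begin{proposition}[The final states are close]\label{prop:states}
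With $M$ and $R$ as in either part of Theorem~\ref{thm:planted},
\[
\rms{\psi_{d+1}(\bx)-\psi_{d+1}(\bz^{(R)})}\le\eps .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:error}, it suffices to show that $2\sum_r\beta_R(r)\le\eps$.

\medskip\noindent\textbf{Part (a).}
Let $u=(\ln K)/d>0$ and $\gamma=e^u-1$, so that $(1+\gamma)^d=K$. We first check
that
\begin{equation}\label{eq:rounds}
R\cdot\ln(1+\gamma^2/16)\ge4du=4\ln K .
\end{equation}
If $u\le4$, we use $\gamma\ge u$ and the bound $\ln(1+v)\ge v/2$ for
$v\in[0,1]$. These give $\ln(1+\gamma^2/16)\ge u^2/32$, and \eqref{eq:rounds}
follows from $R\ge128d/u$. If $u>4$, we use $\gamma\ge e^u/2$. This gives
$\ln(1+\gamma^2/16)\ge2u-\ln64\ge u/2$, and \eqref{eq:rounds} follows from
$R\ge8d$.

By Cauchy--Schwarz, Lemma~\ref{lem:decay}, and \eqref{eq:rounds},
\[
2\sum_{r=1}^d\beta_R(r)\le2\sqrt d\,K\,\|\beta_R\|_\gamma
\le\max\Big\{8d^2K\eta,\ \frac{2d}{K}\Big\}.
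\]
The first term is at most $\eps$ by the choice of $M$, and the second is at most
$\eps$ because $K\ge2d/\eps$.

\medskip\noindent\textbf{Part (b).}
Here $R=d$. Let $c_r=\beta_r(r)+\eta$. For $s<r$, \eqref{eq:pyth} gives
$\alpha_r(s)\le\beta_{r-1}(s)\le\beta_s(s)$. So Lemma~\ref{lem:key} with $j=r$
yields
\[
c_r\le2\eta+2\sum_{s=1}^{r-1}c_s ,
\]
and by induction $c_r\le2\eta\cdot3^{r-1}$. Since
$\beta_d(r)\le\beta_r(r)\le c_r$, we conclude that
\[
2\sum_{r=1}^d\beta_d(r)\le2\eta\cdot3^d\le\eps .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
Apply Fact~\ref{fact:tv} for each outcome of $(\brho,\by,\bH_R)$ and average. By
Proposition~\ref{prop:states}, the total variation distance between
$(\brho,\calA(\bx))$ and $(\brho,\calA(\bz^{(R)}))$ is at most
\[
\E\|\psi_{d+1}(\bx)-\psi_{d+1}(\bz^{(R)})\|\le\eps .
\]
By Lemma~\ref{lem:history}, the second pair has the same distribution as
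$(\brho,\calA(\bz))$.
\end{proof}

\begin{remark}[The limit of this analysis]\label{rem:limit}
The exponent $2$ cannot be lowered using only \eqref{eq:pyth} and
Lemma~\ref{lem:key}. For $0<\eta\le\frac12$, consider the numbers
\[
\beta_j(r)=\eta\,(1+1/R)^{-j/2}\,(1+2/\sqrt R)^{r-1},\qquad
\alpha_j(r)=\beta_j(r)/\sqrt R,
\]
and let $d$ be the largest $r$ with $\beta_0(r)\le1$. They satisfy
\eqref{eq:pyth}. They also satisfy the inequality of Lemma~\ref{lem:key}, because
$\beta_j(r)=\beta_j(1)+2\sum_{s<r}\alpha_j(s)$. Yet $\beta_R(d)>\frac15$ and
$d=O(\sqrt R\log(1/\eta))$. We do not know whether any quantum algorithm behaves
in this way.
\end{remark}

\section{Simulation in few rounds: Proofs of Theorems~\ref{thm:main}
and~\ref{thm:exact}}

\begin{lemma}[Decision trees are planted sources]\label{lem:tree}
Let $T$ be a decision tree of depth $D$. Let $\brho$ be the restriction given by
the path of $T$ on a sample from $\mu$, and let $\bx=\brho\circ\by$ as in
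Definition~\ref{def:planted}. Then:
\begin{enumerate}
\item $\bx\sim\mu$, and $\brho$ is the path of $T$ on $\bx$.
\item Conditioned on $\bH_R$, the strings $\bx$ and $\bz$ are independent and
identically distributed. In particular, $\bz\sim\mu$ and $\bz^{(R)}\sim\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaves of $T$ partition $\Sigma^n$ into subcubes. Sampling $\brho$ selects a
subcube with its probability under $\mu$. Since $\mu$ is a product distribution,
$\brho\circ\by$ is then a sample from $\mu$ conditioned on that subcube. This
proves the first claim.

Now condition on a value of $\bH_R$, with queried set $S$ and answers $a$. By
Lemma~\ref{lem:history} and the first claim, $\bx$ is distributed as $\mu$
conditioned on the value $a$ on $S$. The string $\bz$ is an independent sample
from this same distribution. The statement about $\bz^{(R)}$ follows from the
last part of Lemma~\ref{lem:history}.
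\end{proof}

The next lemma parallelizes any sequential simulator.

\begin{lemma}[Parallelizing a simulator]\label{lem:parallel}
Let $p$ be the acceptance probability of a $d$-round quantum algorithm of width
$t$. Let $T$ be a real-valued decision tree with $\rms{T(\bx)-p(\bx)}\le\xi$ for
$\bx\sim\mu$, where $\xi\in(0,1)$. Run $\Spec(M,R)$ for $T$, with $M$ and $R$ as
in either part of Theorem~\ref{thm:planted} for error $\xi$. Then
\[
\rms{T(\bz)-p(\bx)}\le4\xi .
\]
\end{lemma}

\begin{proof}
The value $T(\bx)$ is a function of $\brho$. So by Lemma~\ref{lem:history},
\begin{align*}
\rms{T(\bz)-T(\bx)}&=\rms{T(\bz^{(R)})-T(\bx)}\\
&\le\rms{T(\bz^{(R)})-p(\bz^{(R)})}+\rms{p(\bz^{(R)})-p(\bx)}
+\rms{p(\bx)-T(\bx)} .
\end{align*}
The first and third terms are at most $\xi$, because $\bz^{(R)}$ and $\bx$ both
have distribution $\mu$. The second is at most $\xi$ by Fact~\ref{fact:tv} and
Proposition~\ref{prop:states}. Adding $\rms{T(\bx)-p(\bx)}\le\xi$ gives the
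lemma.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:exact}]
Let $\mu$ be the uniform distribution on $\zo^n$, and let
$\xi=\eps\sqrt\delta/4$. Apply Theorem~\ref{thm:AA} with accuracy $\xi/\sqrt2$
and exceptional fraction $\xi^2/2$. Since $T$ and $p$ take values in $[0,1]$,
this gives a tree of depth $D=\poly(t,1/\eps,1/\delta)$ with
$\rms{T(\bx)-p(\bx)}\le\xi$.

The classical algorithm runs $\Spec(M,R)$ for $T$ and outputs $T(\bz)$. It makes
at most $RMD$ queries in $R$ rounds. By Lemma~\ref{lem:parallel} and Markov's
inequality,
\[
\Pr\big[\,|T(\bz)-p(\bx)|>\eps\,\big]\le\frac{16\xi^2}{\eps^2}=\delta .
\]
The probability is over the uniform input and the algorithm's own randomness.
Some fixing of that randomness therefore gives a deterministic algorithm that
errs on at most a $\delta$ fraction of inputs.

For Theorem~\ref{thm:main}, use part (a) of Theorem~\ref{thm:planted} with error
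$\xi$ and $K=2t/\xi$. This is allowed because $d\le t$. Then
$M=\poly(t,1/\eps,1/\delta)$ and $\ln K\ge\frac12\ln(2t/(\eps\delta))$, which
gives the stated bound on $R$. For Theorem~\ref{thm:exact}, use part (b), where
$R=d$ and $M=\lceil4\cdot9^d\,t/\xi^2\rceil$.
\end{proof}

\begin{remark}[Running time]
Before its randomness is fixed, the simulator only runs $T$ on $MR+1$ lazily
sampled inputs and keeps a table of the answers it has received. So whenever the
sequential simulator can be implemented in polynomial time, the randomized
$O(d^2)$-round simulator can be too.
\end{remark}

\section{Lifting sequentiality: Proof of Theorem~\ref{thm:puzzle}}

\begin{proof}[Proof of part (i)]
Let $\brho$ be the restriction that records the generator's queries and their
answers. Its coins and $\brho$ determine the puzzle $\bm m$ and the solution
$\bm a$. For fixed coins the generator is a decision tree. So, as in
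Lemma~\ref{lem:tree}, we may sample the oracle as $\bx=\brho\circ\by$, where
$\by\sim\mu$ is independent of $(\brho,\bm m,\bm a)$.

Condition on $\bm m=m$. Then $(\brho,\bx)$ is a planted source of size $D$, and
its distribution is known to any solver that receives $m$. Let $\calA_m$ be the
quantum solver on this puzzle. The classical solver runs $\Spec(M,R)$ for this
source and outputs a sample of $\calA_m(\bz)$.

By Theorem~\ref{thm:planted}, the pairs $(\brho,\calA_m(\bx))$ and
$(\brho,\calA_m(\bz))$ are within total variation distance $\eps$. Given
$\brho$, the solution $\bm a$ is independent of both outputs, since their
remaining randomness comes from $\by$ and from the solvers themselves. Hence
$(\bm a,\calA_m(\bx))$ and $(\bm a,\calA_m(\bz))$ are also within distance
$\eps$, and the two success probabilities differ by at most $\eps$. Averaging
over $m$ completes the proof.
\end{proof}

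\begin{proof}[Proof of part (ii)]
Use the planted source of Lemma~\ref{lem:tree}, and let $\calA$ be the quantum
algorithm. Since $g(\bx)$ is a function of $\brho$, Theorem~\ref{thm:planted}
gives $\Pr[\calA(\bz)=g(\bx)]\ge q-\eps$.

Let $\pi(a)=\Pr[g(\bx)=a\mid\bH_R]$. Given $\bH_R$, the output $\calA(\bz)$ is
independent of $\bx$, so $\E[\max_a\pi(a)]\ge q-\eps$. Given $\bH_R$, the values
$g(\bx)$ and $g(\bz)$ are independent samples from $\pi$, by
Lemma~\ref{lem:tree}. Therefore
\[
\Pr[g(\bz)=g(\bx)]=\E\Big[\sum_a\pi(a)^2\Big]
\ge\Big(\E\big[\max_a\pi(a)\big]\Big)^2\ge(q-\eps)^2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{BDST26b}

\bibitem[AA14]{AA14}
S.~Aaronson and A.~Ambainis.
The need for structure in quantum speedups.
\emph{Theory of Computing}, 10:133--166, 2014.

\bibitem[ACC$^+$22]{ACC22}
P.~Austrin, H.~Chung, K.-M.~Chung, S.~Fu, Y.-T.~Lin, and M.~Mahmoody.
On the impossibility of key agreements from quantum random oracles.
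In \emph{CRYPTO}, 2022.

\bibitem[ACH$^+$23]{ACH23}
A.~Afshar, K.-M.~Chung, Y.-C.~Hsieh, Y.-T.~Lin, and M.~Mahmoody.
On the (im)possibility of time-lock puzzles in the quantum random oracle model.
In \emph{ASIACRYPT}, 2023.

\bibitem[AHU19]{AHU19}
A.~Ambainis, M.~Hamburg, and D.~Unruh.
Quantum security proofs using semi-classical oracles.
In \emph{CRYPTO}, 2019.

\bibitem[BBBV97]{BBBV97}
C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani.
Strengths and weaknesses of quantum computing.
\emph{SIAM Journal on Computing}, 26(5):1510--1523, 1997.

\bibitem[BDST26a]{BDST26a}
G.~Blanc, J.~Docter, C.~Strassle, and L.-Y.~Tan.
Quantum speedups require structure or depth.
arXiv:2608.19158, 2026.

\bibitem[BDST26b]{BDST26b}
G.~Blanc, J.~Docter, C.~Strassle, and L.-Y.~Tan.
Proof of the Aaronson--Ambainis conjecture: An exposition.
arXiv:2611.11626, 2026.

\bibitem[BLZ21]{BLZ21}
J.~Blocki, S.~Lee, and S.~Zhou.
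On the security of proofs of sequential work in a post-quantum world.
In \emph{Conference on Information-Theoretic Cryptography}, 2021.

\bibitem[BM09]{BM09}
B.~Barak and M.~Mahmoody-Ghidary.
Merkle puzzles are optimal: An $O(n^2)$-query attack on any key exchange from a
random oracle.
In \emph{CRYPTO}, 2009.

\bibitem[CFHL21]{CFHL21}
K.-M.~Chung, S.~Fehr, Y.-H.~Huang, and T.-N.~Liao.
On the compressed-oracle technique, and post-quantum security of proofs of
sequential work.
In \emph{EUROCRYPT}, 2021.

\bibitem[CGV25]{CGV25}
J.~Carolan, A.~S.~Gilani, and M.~Vempati.
Quantum advantage and lower bounds in parallel query complexity.
In \emph{ITCS}, 2025.

\bibitem[CKT26]{CKT26}
A.~Cakan, D.~Khurana, and K.~Tomer.
Impossibility of PKE from quantum random oracles via a strong Aaronson--Ambainis
simulation theorem.
arXiv:2612.06198, 2026.

\bibitem[ESP26]{ESP26}
F.~Escudero Guti\'errez, M.~Saucedo, and C.~Palazuelos.
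Optimal inequalities for completely bounded polynomials and the limitations of
quantum query algorithms.
arXiv:2609.05201, 2026.

\bibitem[IR89]{IR89}
R.~Impagliazzo and S.~Rudich.
Limits on the provable consequences of one-way permutations.
In \emph{STOC}, 1989.

\bibitem[JMW17]{JMW17}
S.~Jeffery, F.~Magniez, and R.~de Wolf.
Optimal parallel quantum query algorithms.
\emph{Algorithmica}, 79(2):509--529, 2017.

\bibitem[MMV11]{MMV11}
M.~Mahmoody, T.~Moran, and S.~Vadhan.
Time-lock puzzles in the random oracle model.
In \emph{CRYPTO}, 2011.

\bibitem[Tur26]{Tur26}
D.~Turturean.
A proof of the Aaronson--Ambainis conjecture.
arXiv:2611.09773, 2026.

\bibitem[Unr15]{Unr15}
D.~Unruh.
Revocable quantum timed-release encryption.
\emph{Journal of the ACM}, 62(6), 2015.

\bibitem[YZ21]{YZ21}
T.~Yamakawa and M.~Zhandry.
Classical vs quantum random oracles.
In \emph{EUROCRYPT}, 2021.

\bibitem[YZ24]{YZ24}
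T.~Yamakawa and M.~Zhandry.
Verifiable quantum advantage without structure.
\emph{Journal of the ACM}, 71(3), 2024.

\end{thebibliography}

\end{document}
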